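# Mahler's method and E-functions: Nishioka's theorem over the field of E-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nishioka's theorem, extended by Fernandes to function fields of positive characteristic, gives the transcendence degree of values of Mahler functions over the algebraic numbers. We prove that, in both settings, it remains true over the field generated by all values of E-functions at algebraic points. More precisely, this field is linearly disjoint from the field generated by the values of all Mahler functions, in all bases and at all algebraic points. In particular, no finite automaton generates the expansion of $e$ in an integer base.

## 1. Introduction

When values of analytic functions are algebraically independent, over how large a field do they remain so? In particular, can the numbers treated by Mahler's method be algebraically related to those treated by the Siegel–Shidlovskii method?

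As in [F17], we work in two contexts, described in Section 2. Either $K=\mathbb Q$ and $C=\mathbb C$, or $K=\mathbb F_q(T)$ and $C$ is the completion of an algebraic closure of $\mathbb F_q((1/T))$. The letter $\mathbb K$ denotes a finite extension of $K$ in $C$.

Let $d\ge2$ be an integer, and let $f_1,\dots,f_n\in\mathbb K\{z\}$ be convergent power series such that
$$
\begin{pmatrix}f_1(z^d)\\ \vdots\\ f_n(z^d)\end{pmatrix}=A(z)\begin{pmatrix}f_1(z)\\ \vdots\\ f_n(z)\end{pmatrix},\qquad A\in GL_n(\mathbb K(z)).\tag{1}
$$
Such series are called *Mahler functions*. They extend meromorphically to the open unit disc. A point $\alpha$ is *regular* if no $\alpha^{d^k}$, $k\geq 0$, is a pole of $A$ or of $A^{-1}$. For every regular $\alpha\in\overline K$ with $0<|\alpha|<1$, one has
$$
\operatorname{trdeg}_{\overline K}\{f_1(\alpha),\dots,f_n(\alpha)\}=\operatorname{trdeg}_{\mathbb K(z)}\{f_1(z),\dots,f_n(z)\}.\tag{2}
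$$
This is due to Ku. Nishioka [N] for number fields and to Fernandes [F17] for function fields.

Equality (2) has been refined into lifting theorems [P, AF17, F18]. Over number fields, Adamczewski and Faverjon extended it to several variables [AF20]. They also proved the linear disjointness of Mahler values attached to multiplicatively independent bases or points [AF26]. These results compare Mahler values with one another.

Let $\mathbf E\subset C$ be the field generated over $\overline K$ by the values of all E-functions at algebraic points. For number fields, it contains the values of the exponential and of the Bessel function $J_0$. For function fields, it contains those of the exponentials of all Drinfeld $\mathbb F_q[T]$-modules over $\overline K$. Our results hold in both contexts.

**Theorem 1.1.** *Let $f_1,\dots,f_n\in\mathbb K\{z\}$ satisfy (1), and let $\alpha\in\overline K$, $0<|\alpha|<1$, be regular. Then*
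$$
\operatorname{trdeg}_{\mathbf E}\{f_1(\alpha),\dots,f_n(\alpha)\}=\operatorname{trdeg}_{\mathbb K(z)}\{f_1(z),\dots,f_n(z)\}.
$$

This follows at once from (2) and the next theorem, which has no regularity hypothesis. A *Mahler value* is a number $f(\alpha)$, where $f$ is a Mahler function in any base and $\alpha\in\overline K$, $0<|\alpha|<1$, is not a pole of $f$. Let $\mathbf M$ be the field generated over $\overline K$ by all Mahler values.

**Theorem 1.2.** *The fields $\mathbf M$ and $\mathbf E$ are linearly disjoint over $\overline K$.*

We give two consequences for number fields. The first combines Theorem 1.1 with the Lindemann–Weierstrass theorem.

**Corollary 1.3.** *In Theorem 1.1, suppose that $K=\mathbb Q$ and that the $f_i$ are algebraically independent over $\mathbb K(z)$. If $\beta_1,\dots,\beta_s\in\overline{\mathbb Q}$ are linearly independent over $\mathbb Q$, then*
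$$f_1(\alpha),\dots,f_n(\alpha),e^{\beta_1},\dots,e^{\beta_s}$$
*are algebraically independent.*

For example, $e$ and the Thue–Morse product $\prod_{k\ge0}(1-2^{-2^k})$ are algebraically independent.

**Corollary 1.4.** *Let $\xi$ be an irrational real number that is algebraic over $\mathbf E$, such as $e$, $\sin 1$, $\tan 1$ or $J_0(1)$. Then the expansion of $\xi$ in an integer base $b\ge 2$ is not generated by a finite automaton.*

Indeed, an automatic number belongs to $\mathbf M$, as Cobham observed [Co]. If it is algebraic over $\mathbf E$, it is algebraic by Theorem 1.2. Algebraic automatic numbers are rational [AB].

As far as we know, Corollary 1.4 is new even for $e$. The lower bound for the block complexity of $e$ in [A] does not exclude automatic expansions. In positive characteristic, the closest result to Theorem 1.2 in the literature seems to be due to Denis [D]. He proved for $q\ge3$ that the Carlitz analogues of $e$ and $\pi$, which lie in $\mathbf E$ and $\mathbf M$ respectively, are algebraically independent.

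The proof draws on several earlier ideas. Section 3 recasts the auxiliary construction of Mahler's method as a comparison of Hilbert functions, in the spirit of [B, CZ, AF20], inside Robinson's asymptotic field [R]. Section 4 uses the graded Padé approximations of Chudnovsky [Ch], developed by Zudilin [Z] and by Fischler and Rivoal [FR]. We construct them in an extremal submodule, modelled on the Harder–Narasimhan argument of Faltings and Wüstholz [FW]. This choice allows Shidlovskii's classical argument [S] to supply the zero estimate.

Section 2 fixes the notation and Section 3 gives a criterion for algebraic independence. We prove Theorem 1.2 for number fields in Section 4 and for function fields in Section 5.

## 2. Contexts

### 2.1. Number fields

Here $K=\mathbb Q$ and $C=\mathbb C$. An *E-function* is a series $g=\sum c_iz^i/i!\in\overline{\mathbb Q}[[z]]$ with the following properties. It satisfies a non-zero linear differential equation over $\overline{\mathbb Q}(z)$. The conjugates of $c_i$, and a common denominator of $c_0,\dots,c_i$, are bounded by $e^{O(i+1)}$.

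Each E-function is entire and has its coefficients in a number field. E-functions form a ring that is stable under $d/dz$ and under $z\mapsto\beta z$ for $\beta\in\overline{\mathbb Q}$. We use two known results.

* **André's theorem** [An, §4]. Every E-function satisfies a monic homogeneous linear differential equation with coefficients in $\overline{\mathbb Q}[z,1/z]$.
* **Siegel's lemma** [S, Ch. 3]. Consider $t$ homogeneous linear equations in $t'>t$ unknowns. Suppose that their coefficients are integers of $\mathbb K$ with conjugates bounded by $X\geq1$. Then there is a non-zero solution in integers of $\mathbb K$ with conjugates bounded by $c(ct'X)^{t/(t'-t)}$, where $c$ depends only on $\mathbb K$.

### 2.2. Function fields of characteristic $p>0$

Here $K=\mathbb F_q(T)$, with $q$ a power of $p$ and $|T|=q$. On additive functions, Carlitz's operator $g\mapsto g(Tz)-Tg(z)$ takes the place of the derivative. Accordingly, we call *E-function* an entire series $g=\sum c_kz^{p^k}$, with $c_k\in\overline K$, that satisfies an equation
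$$
\sum_{i,j\geq 0}a_{ij}\,g(\gamma^jz)^{p^i}=0.\tag{3}
$$
The sum is finite, the $a_{ij}\in\overline K$ are not all zero, and $\gamma\in\overline K$ satisfies $|\gamma|>1$.

The equation $\exp_\phi(Tz)=\phi_T(\exp_\phi z)$ of a Drinfeld exponential has this form. The class of E-functions is again stable under $z\mapsto\beta z$ for $\beta\in\overline K$. In both contexts, $\mathbf E$ is therefore generated by values at $1$.

### 2.3. Finite extensions and heights

We write $\|\cdot\|$ for the maximum norm. The absolute logarithmic height of $a\in\mathbb K^N$ is
$$h(a)=\frac1{[\mathbb K:K]}\sum_wd_w\log\max(1,|a_1|_w,\dots,|a_N|_w),$$
where $w$ runs over the places of $\mathbb K$ and $d_w$ is the local degree.

The vector of monomials of degree at most $\delta$ in $a$ has height at most $\delta h(a)$. For a row $a$ and a column $v$ of length $N$, we have $h(av)\le h(a)+h(v)+\log N$. Liouville's inequality reads
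$$
\bigl|\log|a|\bigr|\le\kappa\,h(a)\qquad(a\in\mathbb K^*,\ \kappa=[\mathbb K:K]).\tag{4}
$$

Two extensions of a field are *free* over it if algebraically independent elements of one remain algebraically independent over the other. Over an algebraically closed field, free extensions are linearly disjoint [L, VIII, Thm. 4.12]. Theorem 1.2 thus reduces to the following assertion.

> $(*)$ For finite tuples $\xi$ of Mahler values and $\eta$ of values of E-functions at $1$, the fields $\mathbb K(\xi)$ and $\mathbb K(\eta)$ are free over $\mathbb K$, for some finite extension $\mathbb K$ of $K$.

## 3. A criterion for algebraic independence

Fix $\mathbb K$, positive real numbers $s_n\to\infty$, and a non-principal ultrafilter $\mathcal U$ on the positive integers. "For most $n$" means for all $n$ in some member of $\mathcal U$. For a sequence $a=(a_n)$ in $C$, put
$$\nu(a)=\lim_{\mathcal U}\frac{-\log|a_n|}{s_n}\in[-\infty,+\infty].$$
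The sequences with $\nu>-\infty$ form a ring, in which those with $\nu=+\infty$ form a maximal ideal. On the quotient field, $\nu$ is a valuation. It is ultrametric even when $C=\mathbb C$, because $s_n\to\infty$.

Let $\Omega$ be the completion of this field. Constant sequences embed $C$ in $\Omega$, and $\nu$ is trivial on $C$. For a tuple, $\nu$ denotes the minimum over the coordinates.

Let $\mathbb K^\sharp\subset\Omega$ be the subfield of classes of sequences in $\mathbb K$ of height $O(s_n)$. Let $\mathbb K^\flat$ be the subfield defined by height $o(s_n)$. By (4), a sequence of height $O(s_n)$ has class zero if and only if it vanishes for most $n$. Also by (4), $\nu$ is trivial on $\mathbb K^\flat$.

A finite tuple $x$ in $\mathbb K^\sharp$ is *small* if $\nu(x)>0$. Throughout this section, $L$ is a subfield of $\Omega$ that contains $\mathbb K$ and on which $\nu$ is trivial. Evaluation at a small tuple defines a homomorphism $L[[X]]\to\Omega$. We denote its image by $L[[x]]$.

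This image is a complete Noetherian local domain with residue field $L$. Its maximal ideal $\mathfrak m$ is generated by $x$, and $\nu\ge j\nu(x)$ on $\mathfrak m^j$. By the Hilbert–Samuel theorem [M, §13],
$$
\dim_L\bigl(L[[x]]/\mathfrak m^j\bigr)=O\bigl(j^{\dim L[[x]]}\bigr).\tag{5}
$$

**Lemma 3.1.** *For a small tuple $x$, we have $\dim L[[x]]\le\operatorname{trdeg}_LL(x)$. Equality holds if $L\subset\mathbb K^\flat$.*

*Proof.* Put $l=\operatorname{trdeg}_LL(x)$. The ring $L[[x]]$ is a quotient of the completion of $L[x]$ at the maximal ideal $(x)$. That completion has dimension $l$, which gives the inequality.

Suppose $L\subset\mathbb K^\flat$. By (4), there is a constant $c$ such that $\nu(P(x))\le c\delta$ whenever $P\in L[X]$ has degree at most $\delta$ and $P(x)\ne0$. So the space of these values $P(x)$ injects into $L[[x]]/\mathfrak m^j$ for some $j=O(\delta)$. This space has dimension at least $\delta^l/l!$. Letting $\delta\to\infty$ in (5) gives equality. ∎

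**Proposition 3.2.** *Let $x$ and $u$ be small tuples, with $u$ possibly empty. Suppose that*
$$\dim L[[x,u]]\ge\dim\mathbb K[[x]]+\dim L[[u]].$$
*Then the fraction fields of $\mathbb K[[x]]$ and $L[[u]]$ are free over $\mathbb K$.*

*Proof.* Choose systems of parameters $t$ of $\mathbb K[[x]]$ and $t'$ of $L[[u]]$. The ideal they generate in $L[[x,u]]$ contains a power of each coordinate of $x$ and $u$, so it has finite codimension. By [M, Thm. 8.4], the substitutions $S\mapsto t$ and $S'\mapsto t'$ therefore define finite homomorphisms from formal power series rings:
$$\mathbb K[[S]]\to\mathbb K[[x]],\qquad L[[S']]\to L[[u]],\qquad L[[S,S']]\to L[[x,u]].$$
The third extends the first two. It is injective, because its source is a domain and its target has at least the same dimension.

Comparing coefficients of monomials in $S$ shows that $\mathbb K[[S]]$ and $L[[S']]$ are linearly disjoint over $\mathbb K$ in $L[[S,S']]$. Hence their images have free fraction fields. Freeness is preserved by algebraic extensions. ∎

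We now place Mahler values in this framework.

**Lemma 3.3.** *Let $\xi=f(\alpha)$ be a Mahler value in base $d$, and put $t_m=\alpha^{d^m}$. For a suitable $\mathbb K$, there are a column $F$ over $\mathbb K\{z\}$, a square matrix $B$ over $\mathbb K(z)$, and rows $y_m$ over $\mathbb K$, such that for all large $m$,*
$$\xi=y_mF(t_m),\qquad y_{m+1}=y_mB(t_m),\qquad h(y_m)=O(d^m).$$

*Proof.* Let $\mathbf f$ be a solution of (1) having $f$ as a coordinate, and assume $\alpha\in\mathbb K$. Choose $m_0$ so that, for $m\ge m_0$, the point $t_m$ lies inside the disc of convergence of $\mathbf f$ and is not a pole of $A^{-1}$.

Iterating (1) gives $f(z)=Q(z)\mathbf f(z^{d^{m_0}})$ for a rational row $Q$. Let $J$ bound the order of the pole of $Q$ at $\alpha$. Let $F$ be the column formed by the divided derivatives of $\mathbf f$ of orders $0,\dots,J$. Taking the constant term of the Laurent expansion at $\alpha$ gives $\xi=y_{m_0}F(t_{m_0})$ for some row $y_{m_0}$ over $\mathbb K$.

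Taking divided derivatives of $\mathbf f(z)=A(z)^{-1}\mathbf f(z^d)$ gives $F(z)=B(z)F(z^d)$, where every finite pole of $B$ is a pole of $A^{-1}$. Define $y_m$ by the stated recurrence. Then $\xi=y_mF(t_m)$ and $h(y_{m+1})\le h(y_m)+O(d^m)$. ∎

**Corollary 3.4.** *Let $\xi_1,\dots,\xi_r$ be Mahler values in bases $d_1,\dots,d_r$, with data $(t_{i,m},y_{i,m})$ over a common field $\mathbb K$. Choose integers $m_i(n)$ with $d_i^{m_i(n)}\asymp s_n$, and let $a$ be the class of the tuple $(t_{i,m_i(n)},y_{i,m_i(n)})_i$. Then there is a small tuple $x$ such that $\mathbb K(x)=\mathbb K(a)$ and all $\xi_i$ lie in $\operatorname{Frac}\mathbb K[[x]]$.*

*Proof.* Write $a=(t_i,y_i)_i$. Its coordinates lie in $\mathbb K^\sharp$, and $0<\nu(t_i)<\infty$. The remainder of order $j$ of a convergent series at $t_{i,m}$ is $O_j(|t_{i,m}|^j)$. Hence the class of $F_i(t_{i,m_i(n)})$ is the formal evaluation $F_i(t_i)$, and $\xi_i=y_iF_i(t_i)$ in $\Omega$. Take $x=(t_i,t_i^Jy_i)_i$ with $J$ large. ∎

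## 4. Proof of Theorem 1.2 for number fields

We need the equality of Lemma 3.1 when $L$ is generated by values of E-functions. The next proposition provides it. The essential point is that the exponent depends only on the shape of the matrix $G$, and not on the degrees of its entries.

Put $R=\mathbb K[z,1/z]$.

**Proposition 4.1.** *Let $g$ be a column of E-functions with coefficients in $\mathbb K$, such that $g'=\Gamma g$ for a matrix $\Gamma$ over $R$. Let $G$ be an $N\times M$ matrix over $\mathbb K(g(1))$, with $N,M\geq1$.*

*There are a proper subspace $U\subset\mathbb K^N$ and a real number $H_0$ with the following property. For every $H\ge H_0$ and every column $v\in\mathbb K^N\setminus U$, there is a row $a\in\mathbb K^N$ such that*
$$av\ne0,\qquad h(a)\le H,\qquad\log\|aG\|\le\Bigl(1-\frac N{12M}\Bigr)H.$$

*Proof.* Multiplying $G$ by a non-zero constant changes $\log\|aG\|$ by $O(1)$, which is absorbed in (12) below. So we may assume that its entries lie in $\mathbb K[g(1)]$. The monomials of bounded degree in the coordinates of $g$ satisfy a system of the same kind. Replacing $g$ by these monomials, we may assume that the entries of $G$ are $\mathbb K$-linear forms in $g(1)$.

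**1. Choice of a differential module.**

Let $Y$ be the solution of $Y'=\Gamma Y$ with $Y(1)=I$. It is holomorphic and invertible on the disc $|z-1|<1$, where $g(1)=Y(z)^{-1}g(z)$. Substituting this into the entries of $G$, and using $(Y^{-1})'=-Y^{-1}\Gamma$, we obtain
$$
G=\sum_jG_j(z)g_j(z),\qquad G_j'=-\sum_iG_i\Gamma_{ij}.\tag{6}
$$
The entries of the matrices $G_j$ are $\mathbb K$-linear combinations of those of $Y^{-1}$.

Let $S_\ell$ be the $R$-module of functions spanned by the monomials of degree at most $\ell$ in the entries of $Y^{-1}$. It is stable under $d/dz$. It is free of finite rank, since $R$ is principal. Its rank is positive and grows at most polynomially in $\ell$, so we can fix $\ell$ with $\operatorname{rk}S_{\ell+1}\le2\operatorname{rk}S_\ell$.

Consider the modules of rows $\mathcal V=S_\ell^N$ and $\mathcal W=S_{\ell+1}^M$, and the $R$-linear map
$$\Phi:\mathcal V\to\mathcal W\otimes_R\mathbb K((z)),\qquad\Phi(Q)=\sum_jQG_j\otimes g_j.$$
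By (6), it commutes with $d/dz$.

For a non-zero submodule $\mathcal N\subset\mathcal V$ stable under $d/dz$, let $r(\mathcal N)$ be the dimension of the $\mathbb K((z))$-span of $\Phi(\mathcal N)$. The ratio $r(\mathcal N)/\operatorname{rk}\mathcal N$ takes finitely many values. Among the submodules that minimize it, fix one, $\mathcal N$, of least rank. Put $\rho=\operatorname{rk}\mathcal N$ and $r=r(\mathcal N)$.

Comparison with $\mathcal V$ gives $r/\rho\le2M/N$. Moreover, every stable submodule $\mathcal N'$ of rank $\rho'$ with $0<\rho'<\rho$ satisfies
$$
r(\mathcal N')\,\rho\ge r\rho'+1.\tag{7}
$$

Let $V$ and $W$ be matrices whose rows are $R$-bases of $\mathcal N$ and $\mathcal W$. Write $V'=BV$ and $W'=\widetilde BW$, with $B$ and $\widetilde B$ over $R$. Let $\varphi$ be the matrix of $\Phi|_{\mathcal N}$ in these bases. It has $\rho$ rows, rank $r$, and entries in $\sum_jRg_j$. After multiplying $V$ by a power of $z$, we may assume that these entries are E-functions.

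For a row $P\in R^\rho$, put $\nabla P=P'+PB$. Then
$$
VG=\varphi W,\qquad(PV)'=(\nabla P)V,\qquad(\nabla P)\varphi=(P\varphi)'+P\varphi\widetilde B.\tag{8}
$$
The first identity holds on $|z-1|<1$ and follows from (6). The last expresses that $\Phi$ commutes with $d/dz$.

The matrix $V(1)$ has entries in $\mathbb K$. It is non-zero, because $V\neq 0$ and $V'=BV$ has no singularity at $1$. Hence
$$U=\{v\in\mathbb K^N:V(1)v=0\}$$
is a proper subspace.

If $r=0$, then $V(1)G=0$, and we can take for $a$ a row of $V(1)$. From now on, assume $r\ge1$, and put
$$\theta=\frac1{2\rho},\qquad\lambda=\frac{\rho-\theta}r\ge\frac N{4M}.$$

**2. Construction of the auxiliary row.**

Let $D$ be a large integer. All implied constants below are independent of $D$ and $v$. We look for
$$P(z)=\sum_{j=0}^D\frac{D!}{j!}\,p_jz^j,$$
where each $p_j$ is a row of $\rho$ integers of $\mathbb K$. If $\varphi=\sum\varphi_iz^i/i!$, the coefficient of $z^i$ in $P\varphi$ is
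$$\frac{D!}{i!}\sum_{j\le\min(i,D)}\binom ijp_j\varphi_{i-j}.$$

Fix $r$ columns of $\varphi$ that are independent over $\mathbb K((z))$. We require the corresponding entries of $P\varphi$ to vanish at $0$ to order at least $\lfloor\lambda D\rfloor$. This gives at most $(\rho-\theta)D$ equations in $\rho(D+1)$ unknowns.

After we remove the factors $D!/i!$ and clear denominators, the coefficients of these equations have conjugates bounded by $e^{O(D)}$. Siegel's lemma gives $P\ne0$ for which the conjugates of the $p_j$ are bounded by $e^{O(D)}$.

The other columns of $\varphi$ are fixed $\mathbb K((z))$-linear combinations of the chosen ones. Therefore
$$
\operatorname{ord}_0(P\varphi)\ge\lambda D-O(1).\tag{9}
$$
The coefficient of $z^i$ in $P\varphi$ has norm at most $e^{O(D+i)}D!/i!$. Together with (9), this yields
$$
\max_{|z|\le2}\log\|P(z)\varphi(z)\|\le(1-\lambda)D\log D+O(D).\tag{10}
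$$

**3. Zero estimate.**

Let $\rho'$ be the rank of the family $(\nabla^kP)_{k\ge0}$ over $\mathbb K(z)$. Its first $\rho'$ members are independent. Let $\Pi$ be the matrix having them as rows. The rows $(\nabla^kP)V$, $k\ge 0$, generate a stable submodule $\mathcal N'\subset\mathcal N$ of rank $\rho'$, and $\Pi\varphi$ has rank $r'=r(\mathcal N')$.

The entries of $\Pi$ are Laurent polynomials with exponents between $-O(1)$ and $D+O(1)$. By (8) and (9), the entries of $\Pi\varphi$ have order at least $\lambda D-O(1)$ at $0$.

Write $\Pi=\Pi_0\Sigma$, where $\Sigma$ is the reduced row echelon form of $\Pi$ and $\Pi_0$ is the square submatrix of pivot columns. We claim that the entries of $\Sigma$ are rational functions of degree $O(1)$.

Here is Shidlovskii's argument. Fix an invertible solution $Z$ of $Z'+ZB=0$ near $1$. The row space of $\Pi$ is stable under $\nabla$. Over the field of meromorphic germs at $1$, it is therefore spanned by the rows of $C_0Z$ for some constant matrix $C_0$. Thus the entries of $\Sigma$ are quotients of elements of the fixed finite-dimensional $\mathbb C$-space $\mathcal Z$ spanned by the minors of $Z$. In a fixed basis of the $\mathbb C(z)$-span of $\mathcal Z$, the elements of $\mathcal Z$ have coordinates of bounded degree. If a quotient of two elements of $\mathcal Z$ is rational, it is a quotient of two such coordinates. This proves the claim.

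The matrix $\Sigma\varphi$ has rank $r'$. Choose a non-zero minor of size $r'$. After multiplication by a non-zero polynomial of bounded degree, this minor lies in a fixed finite-dimensional space of power series. Non-zero elements of such a space have bounded order at $0$. So the minor has order at most $O(1)$.

Complete the corresponding $r'$ columns of $\Sigma\varphi$ by unit columns, to a square matrix $Q$ whose determinant is this minor up to sign. In $\Pi_0Q$, there are $r'$ columns of order at least $\lambda D-O(1)$, and the others have order at least $-O(1)$. Consequently
$$
r'\lambda D-O(1)\le\operatorname{ord}_0\det\Pi_0\le\deg\det\Pi_0\le\rho'D+O(1),\tag{11}
$$
where $\deg$ denotes the largest exponent.

If $\rho'<\rho$, then (7) gives
$$r'\lambda\ge\rho'+\frac{1-\theta r'}r\ge\rho'+\frac1{2r}.$$
This contradicts (11) for large $D$. Hence $\rho'=\rho$, $r'=r$ and $\Pi_0=\Pi$.

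By (11), the exponents of the non-zero Laurent polynomial $\det\Pi$ now lie in an interval of length $\theta D+O(1)$. In particular,
$$\operatorname{ord}_1\det\Pi\le D/2+O(1).$$

**4. Specialization at $z=1$.**

Let $v\notin U$, and put $F=PVv$. By (8),
$$\Pi Vv=(F,F',\dots,F^{(\rho-1)})^{\mathsf T}.$$
Multiply by the adjugate of $\Pi$. Since $V(1)v\ne0$, we obtain
$$k:=\operatorname{ord}_1F\le\operatorname{ord}_1\det\Pi+\rho-1\le D/2+O(1).$$
Set $a=(\nabla^kP)(1)\,V(1)\in\mathbb K^N$. Then $av=F^{(k)}(1)\ne0$.

The coefficients of $P$ are integral, with conjugates at most $D!\,e^{O(D)}$. Each of the $k$ applications of $\nabla$ multiplies this bound by $O(D)$ and the common denominator by a fixed integer. This bounds $h(a)$.

Also, $aG=(P\varphi W)^{(k)}(1)$ by (8). We bound this using (10) and Cauchy's inequality on $|z-1|=1/2$. The two estimates are
$$
h(a)\le\tfrac32D\log D+O(D),\qquad\log\|aG\|\le(\tfrac32-\lambda)D\log D+O(D).\tag{12}
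$$

For large $H$, choose $D$ with $2D\log D\le H\le3D\log D$. Then $h(a)\le H$ and $\log\|aG\|\le H-\lambda H/3$. Since $\lambda\ge N/(4M)$, the proposition follows. ∎

*Proof of $(*)$ for number fields.* By André's theorem, the coordinates of $\eta$ occur among those of $g(1)$ for some column $g$ as in Proposition 4.1. Take $\mathbb K$ large enough for $g$, $\Gamma$ and the Mahler values $\xi$.

Put $s_n=n$ and $m_i(n)=\lfloor\log n/\log d_i\rfloor$. Corollary 3.4 gives a small tuple $x$ such that the coordinates of $\xi$ lie in $\operatorname{Frac}\mathbb K[[x]]$.

Let $L=\mathbb K(g(1))\subset\mathbb C\subset\Omega$ and $l=\operatorname{trdeg}_{\mathbb K}\mathbb K(x)$. By Lemma 3.1 and Proposition 3.2, with $u$ empty, it suffices to prove that $\dim L[[x]]\ge l$. Suppose instead that $\dim L[[x]]<l$.

Choose $0<\varepsilon\le1$ and $c>0$ such that $\nu(x)\ge\varepsilon$ and $x$ is represented by tuples of height at most $cs_n$. Fix an integer $\Lambda$ with
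$$
\Lambda\varepsilon-\kappa>\kappa(1+c).\tag{13}
$$

For an integer $\delta\geq1$, define two columns:

* $v$ lists the $N$ monomials of degree at most $\delta$ in $l$ fixed coordinates of $x$ that are algebraically independent over $\mathbb K$;
* $\mu$ lists $M$ monomials in $x$ that form an $L$-basis of $L[[x]]/\mathfrak m^{\Lambda\delta}$.

We have $N\ge\delta^l/l!$, whereas $M=O(\delta^{l-1})$ by (5). Fix $\delta$ so large that $N/(12M)\ge\Lambda+1$.

There is an $N\times M$ matrix $G$ over $L$ with $v\equiv G\mu\pmod{\mathfrak m^{\Lambda\delta}}$. Thus
$$\nu(v-G\mu)\ge\Lambda\varepsilon\delta.$$
Let $U$ be the subspace attached to $G$ by Proposition 4.1. Represent $v$ by columns $v_n\in\mathbb K^N$ of height at most $c\delta s_n$. The coordinates of $v$ are linearly independent over $\mathbb K$, so $v_n\notin U$ for most $n$.

For those $n$ that are large enough, apply Proposition 4.1 with $H=\delta s_n$ to obtain a row $a_n$. Set $a_n=0$ for the other $n$. The class $a$ satisfies $\nu(a)\ge-\kappa\delta$ and $\nu(aG)\ge\Lambda\delta$. Since $\nu(\mu)\ge0$, the identity $av=(aG)\mu+a(v-G\mu)$ gives
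$$\nu(av)\ge(\Lambda\varepsilon-\kappa)\delta.$$

On the other hand, for most $n$ the number $a_nv_n$ is non-zero and has height at most $(1+c)\delta s_n+\log N$. By (4), we get $\nu(av)\le\kappa(1+c)\delta$. This contradicts (13). ∎

## 5. Proof of Theorem 1.2 for function fields

In positive characteristic, values of E-functions have representations like those of Lemma 3.3, at the scale $kp^k$ instead of $d^m$. The extra factor $k$ will give the independence.

**Lemma 5.1.** *Let $g=\sum c_kz^{p^k}$ be an E-function satisfying (3). Put $z_k=\gamma^{p^k}$ and $w_k=\sum_{j<k}c_j$. For a suitable $\mathbb K$ containing $\gamma$ and all $c_k$, there are columns $u_k$ over $\mathbb K$ with first coordinate $c_k$, a matrix $B$ of rational functions over $\mathbb K$, and $c>0$, such that for large $k$,*
$$u_{k+1}=B(z_k)u_k^{(p)},\qquad h(u_k,w_k)=O(kp^k),\qquad\log\|u_k\|\le-ckp^k.$$
*Here $u^{(p)}$ denotes the coordinatewise $p$-th power.*

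*Proof.* Put $P_i(X)=\sum_ja_{ij}X^j$, and choose $r\geq1$ with $P_i=0$ for $i>r$. Taking $p$-th roots in (3) if necessary, we may assume $P_0\ne0$. The coefficient of $z^{p^k}$ in (3) gives
$$
\sum_{i=0}^rP_i(z_k)\,c_{k-i}^{p^i}=0\qquad(k\ge r).\tag{14}
$$
Since $P_0(z_k)\ne0$ for large $k$, all $c_k$ lie in one finite extension $\mathbb K$. The columns
$$u_k=(c_k,c_{k-1}^p,\dots,c_{k-r+1}^{p^{r-1}})^{\mathsf T}$$
satisfy the required recurrence, with a companion matrix $B$. Hence $h(u_{k+1})\le p\,h(u_k)+O(p^k)$, and the height bounds follow.

Put $\tau_k=|c_k|^{1/p^k}$, which tends to $0$ because $g$ is entire. If $P_i\ne0$, then for large $k$ the number $|P_i(z_k)|$ is a constant multiple of $|\gamma|^{p^k\deg P_i}$.

In (14), isolate the term with the largest index $i$ among those for which $\deg P_i$ is maximal. Take $p^k$-th roots and shift $k$. For some $c'>0$ and all large $k$, we get
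$$\tau_k\le e^{c'/p^k}\max_{1\le i\le r}\max\bigl(\tau_{k+i},|\gamma|^{-1}\tau_{k-i}\bigr).$$
For large $k$, the numbers $\sigma_k=e^{-3c'/p^k}\tau_k$ then satisfy
$$\sigma_k\le\max_{1\le i\le r}\max\bigl(e^{-c'/(2p^k)}\sigma_{k+i},\ |\gamma|^{-1/2}\sigma_{k-i}\bigr).$$

Let $\mu_k=\max_{j\ge k}\sigma_j$. If $\mu_k>0$, apply the last inequality at an index where this maximum is attained. The terms with later indices are strictly smaller than $\mu_k$, so $\mu_k\le|\gamma|^{-1/2}\mu_{k-r}$. Thus $\tau_k$ decays geometrically, which gives the bound for $\|u_k\|$. ∎

An *orbit* is a sequence of tuples $a_m$ over $\mathbb K$, defined for large $m$, such that $a_{m+1}=\Theta(a_m)$. Here $\Theta$ is a tuple of rational functions over $\mathbb K$ whose denominators vanish at no $a_m$. The sequences $(t_m,y_m)$ and $(z_k,u_k,w_k)$ above are orbits.

**Lemma 5.2.** *Let $(a_{i,m})_m$, for $1\le i\le r$, be orbits of heights $O(d_i^m)$, where $d_i\geq 2$. Let $(b_k)$ be an orbit of height $O(kp^k)$. There are sequences $m_i(n)$ and $k(n)$ tending to infinity such that:*

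1. *$d_i^{m_i(n)}\asymp s_n:=k(n)p^{k(n)}$ for every $i$;*
2. *the classes $a$ of $(a_{i,m_i(n)})_i$ and $b$ of $b_{k(n)}$ generate subfields of $\Omega$ that are free over $\mathbb K$.*

*Proof.* Consider multi-indices $\mathbf i=(m_1,\dots,m_r,k)$ whose entries are large enough for the orbits to be defined. Put $Q(\mathbf i)=(a_{1,m_1},\dots,a_{r,m_r},b_k)$. For a set $I$ of multi-indices, let $V(I)$ be the Zariski closure of $Q(I)$ over $\overline K$.

For $\mathbf j\in\mathbb N^{r+1}$, the passage from $Q(\mathbf i)$ to $Q(\mathbf i+\mathbf j)$ is given by a rational map regular at all the points $Q(\mathbf i)$. Hence
$$
Q(\mathbf i)\in V(I)\ \Longrightarrow\ Q(\mathbf i+\mathbf j)\in V(I+\mathbf j).\tag{15}
$$

Define two vectors of $\mathbb R^r$ by
$$\ell(\mathbf i)=(m_i\log d_i-k\log p)_i,\qquad\psi(\mathbf i)=\ell(\mathbf i)-(\log k,\dots,\log k).$$
For each large $k$ we can choose the $m_i$ so that $\psi$ stays bounded. So there is $\omega\in\mathbb R^r$ for which all the sets
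$$I_\varepsilon=\{\mathbf i:\|\psi(\mathbf i)-\omega\|<\varepsilon,\ k>1/\varepsilon\}$$
are non-empty.

By Noetherianity, we can fix $\varepsilon$ so that $V=V(I_{\varepsilon'})$ and the closure $Y$ of $\{b_k:k>1/\varepsilon'\}$ are independent of $\varepsilon'\in(0,\varepsilon]$. Put $Z=\{\mathbf i:Q(\mathbf i)\in V\}$.

**1. If $\mathbf j\in\mathbb N^{r+1}$ and $\|\ell(\mathbf j)\|<\varepsilon$, then $Z+\mathbf j\subset Z$.**

For fixed $\mathbf j$, we have $\psi(\mathbf i+\mathbf j)=\psi(\mathbf i)+\ell(\mathbf j)+O(1/k)$. Thus $I_{\varepsilon'}+\mathbf j\subset I_\varepsilon$ for small $\varepsilon'$. Apply (15) with $I=I_{\varepsilon'}$.

**2. For $\mathbf e=(0,\dots,0,1)$, we have $Z+\mathbf e\subset Z$.**

Consider the vectors $\mathbf j\in\mathbb N^{r+1}$ with $\|\ell(\mathbf j)\|<\varepsilon/2$. Their last coordinates form a set with bounded gaps, because a rotation of a torus returns to any neighbourhood of $0$ with bounded gaps.

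Given $\mathbf i\in I_{\varepsilon'}$ with last coordinate $k$, choose such a $\mathbf j$ with last coordinate $k-k/p+O(1)$. Put $\mathbf i'=\mathbf i+\mathbf e-\mathbf j$. Its last coordinate is $k/p+O(1)$. The resulting change in the term $\log k$ cancels $\ell(\mathbf e)$, so
$$\psi(\mathbf i')=\psi(\mathbf i)-\ell(\mathbf j)+O(1/k),$$
with a constant independent of $\mathbf i$ and $\varepsilon'$.

For small $\varepsilon'$, all entries of $\mathbf i'$ are therefore large and $\mathbf i'\in I_\varepsilon\subset Z$. By Step 1, $\mathbf i+\mathbf e=\mathbf i'+\mathbf j\in Z$. Thus $I_{\varepsilon'}+\mathbf e\subset Z$, and (15) gives the assertion.

**3. Choice of the sequences.**

Let $X$ be the closure of the projection of $Q(I_\varepsilon)$ to the $a$-coordinates. By Step 2 and the definition of $Y$, we have $V=X\times Y$. Choose irreducible components $X_0$ of $X$ and $Y_0$ of $Y$. Then $X_0\times Y_0$ is a component of $V$, so each $Q(I_{\varepsilon/n})$ meets it in a dense subset.

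Enumerate the countably many polynomials over $\mathbb K$ that do not vanish identically on $X_0\times Y_0$. Choose $\mathbf i(n)\in I_{\varepsilon/n}$ such that $Q(\mathbf i(n))$ lies in $X_0\times Y_0$ and is not a zero of any of the first $n$ polynomials.

Assertion 1 holds because $\psi(\mathbf i(n))$ is bounded. The coordinates of $a$ and $b$ then lie in $\mathbb K^\sharp$. By (4), a polynomial over $\mathbb K$ vanishes at $(a,b)$ exactly when it vanishes on $X_0\times Y_0$. Hence $a$, $b$ and $(a,b)$ have transcendence degrees $\dim X_0$, $\dim Y_0$ and $\dim X_0+\dim Y_0$ over $\mathbb K$. This is assertion 2. ∎

*Proof of $(*)$ for function fields.* Apply Lemma 5.1 to the E-functions defining $\eta$, and concatenate the resulting orbits into $b_k=(z_k,u_k,w_k)$. We may include among these functions the Carlitz exponential for $\mathbb F_p[T]$, whose coefficients $c_k$ are all non-zero.

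Over a common field $\mathbb K$, apply Lemma 5.2 to $(b_k)$ and to the orbits of the Mahler values $\xi$. Let $a$ and $b=(z,u,w)$ be the resulting classes. Corollary 3.4 gives a small tuple $x$ with $\mathbb K(x)=\mathbb K(a)$ and with the coordinates of $\xi$ in $\operatorname{Frac}\mathbb K[[x]]$.

Since $h(z_k)=O(p^k)=o(kp^k)$, the field $L=\mathbb K(z)$ lies in $\mathbb K^\flat$. The tuple $u$ is small and has a non-zero coordinate $u_*$.

For each of our E-functions, the recurrence gives $c_{k+j}=H_j(z_k,u_k)$ for large $k$. Here $H_j$ is homogeneous of degree $p^j$ in $u_k$, with coefficients rational in $z_k$. By Lemma 5.1, the class of $\sum_{j\ge J}c_{k(n)+j}$ has valuation at least $cp^J$. The corresponding value therefore satisfies
$$\eta_i=w_i+\sum_{j\ge0}H_j(z,u)\in w_i+L[[u]],$$
where $w_i$ denotes the matching coordinate of $w$.

For large $J$, the tuple $\tilde u=(u,u_*^Jw)$ is small. We have $L(\tilde u)=\mathbb K(b)$, and the coordinates of $\eta$ lie in $\operatorname{Frac}L[[\tilde u]]$. Lemmas 3.1 and 5.2 give
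$$\dim L[[x,\tilde u]]=\operatorname{trdeg}_{\mathbb K}\mathbb K(x)+\operatorname{trdeg}_LL(\tilde u)=\dim\mathbb K[[x]]+\dim L[[\tilde u]].$$
Proposition 3.2 now proves $(*)$. This completes the proof of Theorem 1.2, and hence of Theorem 1.1. ∎

## 6. Perspectives

It is natural to ask whether $\mathbf M$ is also linearly disjoint from the field generated by the values of G-functions. This would imply that $\pi$ and $\log2$ are not automatic. We do not prove it. The argument at the end of Section 4 applies to any subfield of $\mathbb C$ satisfying the conclusion of Proposition 4.1, but our proof of that proposition needs the factorial decay in (10).

Our results are also qualitative. An independence measure for Mahler values over a finitely generated subfield of $\mathbf E$ would require an effective version of Section 3.

## References

[A] B. Adamczewski, *On the expansion of some exponential periods in an integer base*, Math. Ann. 346 (2010).

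[AB] B. Adamczewski, Y. Bugeaud, *On the complexity of algebraic numbers I. Expansions in integer bases*, Ann. of Math. 165 (2007).

[AF17] B. Adamczewski, C. Faverjon, *Méthode de Mahler : relations linéaires, transcendance et applications aux nombres automatiques*, Proc. London Math. Soc. 115 (2017).

[AF20] B. Adamczewski, C. Faverjon, *Mahler's method in several variables and finite automata*, arXiv:2012.08283.

[AF26] B. Adamczewski, C. Faverjon, *Linear disjointness and values of Mahler M-functions*, arXiv:2611.12396.

[An] Y. André, *Séries Gevrey de type arithmétique, I*, Ann. of Math. 151 (2000).

[B] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[Ch] G. V. Chudnovsky, *On some applications of diophantine approximations*, Proc. Natl. Acad. Sci. USA 81 (1984).

[Co] A. Cobham, *On the Hartmanis–Stearns problem for a class of tag machines*, 9th Annual Symposium on Switching and Automata Theory (1968).

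[CZ] P. Corvaja, U. Zannier, *S-unit points on analytic hypersurfaces*, Ann. Sci. École Norm. Sup. 38 (2005).

[D] L. Denis, *Indépendance algébrique et exponentielle de Carlitz*, Acta Arith. 69 (1995).

[F17] G. Fernandes, *Méthode de Mahler en caractéristique non nulle : un analogue du théorème de Ku. Nishioka*, arXiv:1707.08033.

[F18] G. Fernandes, *Regular extensions and algebraic relations between values of Mahler functions in positive characteristic*, arXiv:1808.00719.

[FR] S. Fischler, T. Rivoal, *Rational approximations to values of E-functions*, preprint (2023).

[FW] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).

[L] S. Lang, *Algebra*, 3rd ed., Springer, 2002.

[M] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.

[N] Ku. Nishioka, *New approach in Mahler's method*, J. reine angew. Math. 407 (1990).

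[P] P. Philippon, *Groupes de Galois et nombres automatiques*, J. London Math. Soc. 92 (2015).

[R] A. Robinson, *Function theory on some nonarchimedean fields*, Amer. Math. Monthly 80 (1973).

[S] A. B. Shidlovskii, *Transcendental Numbers*, de Gruyter, 1989.

[Z] W. Zudilin, *On rational approximations of values of a certain class of entire functions*, Sb. Math. 186 (1995).
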